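\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\D}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imm}{Im}

\begin{document}
\title[The Signorini Problem with Coulomb Friction]{Regularity for the Signorini Problem with Coulomb Friction for the Homogeneous, Isotropic Lam\'e System}
\author{Claude}
\date{Autonomous unpublished manuscript}

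\begin{abstract}
We study the three-dimensional Signorini problem with Coulomb friction near points at which the body slips. For every friction coefficient we prove that the stress is H\"older continuous, that the regular free boundary is a $C^{1,\alpha}$ curve and that, for smooth data, $\mathcal H^1$-almost every free boundary point is regular or degenerate. Below an explicit threshold, which admits all coefficients up to $2/\sqrt3$ when Poisson's ratio is nonnegative, we obtain the optimal regularity of the solution and the dichotomy at every free boundary point. The proofs rest on a maximum principle for the contact pressure which holds however large the friction is.
\end{abstract}

\maketitle

\section{The Frictional Contact Problem for Homogeneous, Isotropic Materials}

\subsection{Set-up}
An elastic body pressed against a rough rigid obstacle experiences friction in addition to the non-penetration constraint. We consider a homogeneous, isotropic body with flat boundary in three dimensions. Its displacement $u=(u',u^3)\in H^1(B_1^+;\R^3)$ and its stress $\sigma=\mu(\nabla u+\nabla u^T)+\lambda(\di u)I$ satisfy
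\begin{equation}\label{eq:main}
\begin{split}
&\di\sigma=F\quad\text{in }B_1^+,\\
&u^3\ge\varphi,\quad p\ge0,\quad p\,(u^3-\varphi)=0,\quad \sigma'=\F p\,s\quad\text{on }B_1'.
\end{split}
\end{equation}
Here $p=-\sigma_{33}$ is the contact pressure, $\sigma'=(\sigma_{13},\sigma_{23})$, and $\mu>0$, $3\lambda+2\mu>0$. Throughout, $F\in L^\infty$, $\varphi\in C^{1,1}$, and the friction coefficient $\F\ge0$ is Lipschitz. The slip direction $s:B_1'\to\R^2$, $|s|\le1$, obeys one of the two classical laws:
\begin{itemize}
\item[(P)] \emph{prescribed sliding}: $s$ is a given Lipschitz field;
\item[(C)] \emph{the static Coulomb law}: $s$ is an unknown Borel field with $s=u'/|u'|$ $p$-almost everywhere on $\{u'\ne0\}$.
\end{itemize}
In case (C) we call $x_0\in B_1'$ a \emph{slip point} if the trace of $u'$ has a nonzero essential limit at $x_0$. In case (P) all points of $B_1'$ are slip points. The set of slip points is denoted by $S$.

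For $\F=0$ the regularity theory is well developed. After Kinderlehrer's $H^2$ estimates \cite{Ki}, Schumann \cite{Sch} proved $C^{1,\alpha}$ regularity, and Andersson \cite{And} obtained the optimal $C^{1,1/2}$ regularity and the regularity of the free boundary near regular points. R\"uland and Shi \cite{RS} showed that the problem is locally the obstacle problem for the half-Laplacian, and so transferred the finer scalar theory to it.

With friction much less is known. The problem, formulated in \cite{DL}, is no longer a minimization problem. For (C), existence and fractional Sobolev estimates were obtained for small $\F$ in \cite{NJH,Ja}, see also \cite{EJK}. In the plane, explicit sliding solutions are classical \cite{Jo}, and existence and regularity results without smallness of $\F$ can be found in \cite{BJ,BI1,BI2}. We do not know of a published result on the continuity of the stress up to the edge of the contact zone, or on the regularity of that edge, in three dimensions with friction. The nearest scalar results concern the obstacle problem for $(-\D)^{1/2}+b\cdot\nabla$ and other non-symmetric operators with positive kernels \cite{FR,FRS}.

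\subsection{Main results}
Set
\[
c_0=\frac{2\mu(\lambda+\mu)}{\lambda+2\mu},\qquad b=\frac{\mu\F}{\lambda+2\mu}\,s,\qquad \gamma=\sup_{B_1'}\frac{\mu\F}{\lambda+2\mu}.
\]
For unit vectors $e\in\R^2$ we define the exponents
\[
\beta(b,e)=\frac12-\frac1\pi\arctan(b\cdot e),\qquad \beta_0=\frac12-\frac1\pi\arctan\gamma .
\]
Our first result needs no restriction on the size of the friction.

\begin{thm}\label{thm:holder}
Let $u$ be a weak solution of \eqref{eq:main} with (P) or (C). Then $S$ is open and $u\in C^{1,\alpha}_{loc}(B_1^+\cup S)$ for some $\alpha=\alpha(\gamma)>0$.
\end{thm}

We can therefore speak of the free boundary $\Gamma_u=S\cap\p\{x\in S:u^3>\varphi\}$.

\begin{defi}\label{def:reg}
Let $g=c_0(u^3-\varphi)$. A point $x_0\in\Gamma_u$ is \emph{regular} if there are $a>0$ and a unit vector $e$ such that, with $\beta=\beta(b(x_0),e)$,
\[
g(x_0+x)=\frac{a}{1+\beta}(x\cdot e)_+^{1+\beta}+o(|x|^{1+\beta}),\qquad p(x_0+x)=a\sin(\pi\beta)(x\cdot e)_-^{\beta}+o(|x|^{\beta}).
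\]
It has \emph{order at least $1+\beta$} if $g(x_0+x)=O(|x|^{1+\beta})$ and $p(x_0+x)=O(|x|^\beta)$. It is \emph{degenerate} if it has order at least $1+\beta$ for every $\beta<1$.
\end{defi}

\begin{thm}\label{thm:opt}
Let $u$ be as in Theorem \ref{thm:holder} and suppose that $\gamma\le1/\sqrt3$. Then $u\in C^{1,\beta_0}_{loc}(B_1^+\cup S)$, and every point of $\Gamma_u$ is regular or degenerate.
\end{thm}

The exponent $\beta_0$ is sharp, see Remark \ref{rmk:sharp}. The hypothesis holds for all $\F\le2/\sqrt3\approx1.15$ if $\lambda\ge0$, and for all $\F\le2$ if Poisson's ratio is $0.3$. For $\F=0$ we recover the $C^{1,1/2}$ regularity. The last result describes the free boundary, again for arbitrary friction.

\begin{thm}\label{thm:fb}
Let $u$ be as in Theorem \ref{thm:holder}.
\begin{itemize}
\item[(i)] The regular points form a relatively open subset of $\Gamma_u$ which is locally a $C^{1,\alpha}$ curve.
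\item[(ii)] Suppose that $F,\varphi,\F$ and, in case (P), $s$ are smooth. Let $\beta\in(0,1)$. Then, outside a set of Hausdorff dimension at most $\beta$, every point of $\Gamma_u$ is regular or has order at least $1+\beta$.
\end{itemize}
\end{thm}

In the setting of (ii), $\mathcal H^1$-almost every free boundary point is thus regular or degenerate, and the optimal order $1+\beta_0$ is reached outside a set of dimension at most $\beta_0$. We do not know whether these exceptional sets can be non-empty when $\gamma>1/\sqrt3$. Nothing is claimed at points where the body sticks.

The reduction of \cite{Sch,RS} would lead, for constant $b$, to an obstacle problem for the operator with symbol $|\xi|^2/(|\xi|+ib\cdot\xi)$. This operator violates the maximum principle precisely when $|b|>1/\sqrt3$. We use instead the equivalent equation
\begin{equation}\label{eq:idea}
\D g+(-\D)^{1/2}p+\di(bp)=h,\qquad g\ge0,\quad p\ge0,\quad gp=0 .
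\end{equation}
In it the gap and the pressure are each acted on by an operator with a maximum principle, whatever the size of $b$. This makes $g$ almost subharmonic and $p$ a subsolution, and it leads to a Kato inequality for the increments of $(g,p)$.

Athanasopoulos and Milakis \cite{AM} recently studied the segregation system $\D g+(-\D)^{\varsigma}p=0$, $\varsigma>\frac12$, without drift, and reduced it to a fractional obstacle problem. For \eqref{eq:idea} no comparable scalar theory is available to reduce to. Nondegeneracy through the sign of $\D g$ appears in \cite{BFR,AM}, and the analogue of \eqref{eq:incr} below in \cite{AM}. We also use Silvestre's truncated fundamental solution \cite{Si}, a linearization in the spirit of \cite{And}, and the choice of blow-up and blow-down scales of \cite{CRS,FRS}. Measuring how a solution crosses its translates is an idea which we take from \cite{CSV}.

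\subsection{Outline}
Section \ref{sec:aux} computes the boundary operators. Section \ref{sec:red} reduces \eqref{eq:main} to \eqref{eq:idea} and shows how to freeze $b$. Section \ref{sec:holder} contains the H\"older estimates, and Section \ref{sec:flat} treats flat and global solutions. The theorems are proved in Section \ref{sec:proofs}.

\subsection{Notation}
\begin{itemize}
\item $B_r^+(x)$ is a half-ball in $\{x_3>0\}$ centred at $x\in\R^2=\R^2\times\{0\}$, and $B_r'(x)$ is its flat part. In equations on $\R^2$ the operators $\nabla,\di,\D$ are tangential. We write $|D|=(-\D)^{1/2}$, $\delta_yv=v(\cdot+y)-v$ and $t_\pm=\max(\pm t,0)$. The Poisson extension is $\E$, and $[\cdot]_\theta$ is the $C^\theta$ seminorm.
\item For a \emph{weak solution}, $\sigma e_3\in H^{-1/2}_{loc}(B_1')$ is defined by Green's formula, and complementarity means $\langle p,\eta(u^3-\varphi)\rangle=0$ for all $\eta\in C_c^\infty(B_1')$. The pressure is then a Radon measure which does not charge sets of zero $H^{1/2}$-capacity. In (C), $u'$ is the quasi-continuous representative.
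\item We always have $|b|\le\gamma$, and all constants may depend on $\gamma$. We fix $\delta=\beta_0/4$ and $\theta=1-\delta$, so that $\beta_0\le\beta(b,e)\le\theta-3\delta$.
\end{itemize}

\section{Computation of the Auxiliary Operators}\label{sec:aux}

We begin with a local relation between the normal displacement and the tractions.

\begin{prop}\label{prop:identity}
Let $u\in H^1(B_1^+)$ satisfy $\di\sigma=0$. Then $P=-\sigma_{33}-(\lambda+\mu)x_3\p_3\di u$ is harmonic, locally square integrable up to $B_1'$, and has trace $-\sigma_{33}$. Moreover,
\[
c_0\D u^3=\p_3P-\frac{\mu}{\lambda+2\mu}\di\sigma'\quad\text{on }B_1'.
\]
\end{prop}

\begin{proof}
The function $\omega=\di u\in L^2$ is harmonic, so $x_3\p_3\omega$ is locally square integrable. After tangential mollification we may assume that $u$ is smooth up to the boundary. From $\mu\D_{\R^3}u^3=-(\lambda+\mu)\p_3\omega$ we get $\D_{\R^3}\sigma_{33}=-2(\lambda+\mu)\p_3^2\omega$, so $P$ is harmonic. The same equation gives
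\[
-\di\sigma'=\p_3\sigma_{33}=-(\lambda+2\mu)\p_3\omega-2\mu\D u^3 .
\]
On $B_1'$ we have $\p_3P=\di\sigma'-(\lambda+\mu)\p_3\omega$. Eliminating $\p_3\omega$ proves the claim.
\end{proof}

For constant $b$ we set $A_b=|D|+b\cdot\nabla$ and $L_b=-\D A_b^{-1}$. Away from the origin, $A_b$ has the convolution kernel $-J$, where $J=(2\pi)^{-1}|x|^{-3}$.

\begin{lem}\label{lem:kernel}
Let $\epsilon=|b|/\sqrt{1+|b|^2}$ and let $\vartheta$ be the angle between $x$ and $b$. The fundamental solutions of $A_b$ and $L_b$ are
\[
G_b(x)=\frac{1}{2\pi(1+|b|^2)\,|x|\,(1-\epsilon\cos\vartheta)}\qquad\text{and}\qquad\frac{|x|-b\cdot x}{2\pi|x|^2}.
\]
Away from the origin, $L_b$ has the kernel $-J_b$ with
\[
J_b(x)=\frac{1+2\epsilon^2-3\epsilon\cos\vartheta}{2\pi(1+|b|^2)\,|x|^3\,(1-\epsilon\cos\vartheta)^3}.
\]
Hence $J_b\ge0$ if and only if $|b|\le1/\sqrt3$, and in that case $J_b>0$ off one ray.
\end{lem}

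\begin{proof}
Integrating the semigroup of $A_b$ gives $G_b=\frac1{2\pi}\int_0^\infty t\,(t^2+|x-tb|^2)^{-3/2}dt$. The formula for $G_b$ follows from
\[
\int_0^\infty\frac{t\,dt}{(At^2-2Bt+C)^{3/2}}=\frac1{\sqrt A\,(\sqrt{AC}-B)}.
\]
The second fundamental solution is that of $L_b^{-1}=|D|^{-1}+b\cdot\nabla(-\D)^{-1}$. Finally $J_b=\D G_b$, and $\D(|x|^{-1}\phi(\vartheta))=|x|^{-3}(\phi''+\phi)$. The minimum of the numerator of $J_b$ is $(1-\epsilon)(1-2\epsilon)$.
\end{proof}

Let $M=A_b$ with arbitrary $b$, or $M=L_b$ with $|b|\le1/\sqrt3$. The symbol of $M$ is homogeneous of degree one and smooth off the origin. With $K=J$ or $K=J_b$ and a constant vector $c$ we therefore have
\begin{equation}\label{eq:levy}
Mv(x)=\int\big(v(x)-v(x-z)-\mathbf 1_{|z|<1}\,z\cdot\nabla v(x)\big)K(z)\,dz+c\cdot\nabla v(x),\qquad K\ge0 .
\end{equation}
In both cases the fundamental solution $G$ is comparable to $|x|^{-1}$.

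\begin{lem}\label{lem:mean}
For such $M$ there are $0\le\Phi\in L^1$, supported in $\overline{B_1'}$ and with $|\nabla\Phi|\le C|x|^{-2}$, and a smooth probability density $\kappa$ such that
\begin{equation}\label{eq:mean}
v-\kappa_r*v=r\,\Phi_r*Mv
\end{equation}
for all measures $v$ with $\int(1+|x|)^{-3}d|v|<\infty$. Here $\kappa_r=r^{-2}\kappa(\cdot/r)$, and likewise for $\Phi$. Outside $\overline{B_1'}$ we have $\kappa=K*\Phi$, so $\kappa$ and its derivatives are $O((1+|x|)^{-3})$. If $M=A_b$, then $\kappa>0$.
\end{lem}

\begin{proof}
Let $t_0=\max_{|x|=1}G$. Let $\Psi$ be smooth, concave and nondecreasing, with $\Psi(t)=t$ for $t\le t_0$ and $\Psi$ constant for large $t$. Put $\Phi=G-\Psi(G)$ and $\kappa=M\Psi(G)=\delta_0-M\Phi$. This gives \eqref{eq:mean}, $\int\kappa=1$ and the formula outside the unit disc. By \eqref{eq:levy} and concavity, $\kappa\ge\Psi'(G)MG=0$ off the origin. At the origin $\Psi(G)$ is maximal, so $\kappa(0)\ge0$. Both inequalities are strict if $K>0$.
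\end{proof}

\section{Reductions}\label{sec:red}

A \emph{pair} $w=(g,P)$ in $B_r$ consists of $g\in H^{1/2}_{loc}(B_r')$ and a harmonic function $P$ in $B_r^+$ which is locally square integrable up to $B_r'$. The trace of $P$ is always called $p$. We consider the system
\begin{equation}\label{eq:S}
\D g=\p_3P-\di(bp+f),\qquad g\ge0,\quad p\ge0,\quad gp=0\quad\text{on }B_r',
\end{equation}
with bounded Borel fields $b$ and $f$. A \emph{$b$-solution} is a solution with constant $b$ and $f=0$. Once $g$ is known to be continuous, we write $\Omega=\{g>0\}$ and $\Gamma=\p\Omega$. The system is preserved by positive multiples and by the rescaling $w_{x,r}=(r^{-1}g(x+r\cdot),P(x+r\cdot))$. We use the norms
\[
\|w\|_{x,r}=\|w_{x,r}\|_{0,1}=r^{-2}\|g\|_{L^2(B_r'(x))}+r^{-3/2}\|P\|_{L^2(B_r^+(x))},\qquad\|w\|_r=\|w\|_{0,r}.
\]

Let $u$ solve \eqref{eq:main}. Let $u_F$ be the traction-free half-space solution whose load is a cut-off of $F$. Apply Proposition \ref{prop:identity} to $u-u_F$. Locally this produces a solution of \eqref{eq:S} with the contact pressure $p$ and with
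\begin{equation}\label{eq:gf}
g=c_0(u^3-\varphi),\qquad f=c_0\nabla(\varphi-u_F^3).
\end{equation}
By the $W^{2,q}$ estimates for $u_F$, the field $f$ is H\"older continuous with every exponent below one. It is smooth if $F$ and $\varphi$ are.

We use some standard facts on traces of harmonic functions, cf.~\cite{LM}. If $\chi\in C_c^\infty(B_1')$ and $q=\chi p$, then
\[
\|q\|_{H^{-1/2}}\le C\|P\|_{L^2(B_1^+)},\qquad\|q\|_{H^{-3/2}}\le C\|x_3P\|_{L^2(B_1^+)} .
\]
Moreover $P-\E q$ extends harmonically across the interior of $\{\chi=1\}$. There the equation in \eqref{eq:S} takes the form
\begin{equation}\label{eq:nonlocal}
\D g+|D|q+\di(bq+f)=h,\qquad h=\p_3(P-\E q),
\end{equation}
and all derivatives of $h$ are locally bounded by $C\|x_3P\|_{L^2(B_1^+)}$.

For constant $b$ there are explicit solutions. With $\tau=x\cdot e$, $z=\tau+ix_3$ and $\beta=\beta(b,e)$, let
\begin{equation}\label{eq:model}
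W_e=\Big(\frac{\tau_+^{1+\beta}}{1+\beta},\ \Imm z^\beta\Big),\qquad W_{e,t}=W_e(\cdot-te).
\end{equation}
The pressure of $W_e$ is $\sin(\pi\beta)\tau_-^\beta$. Since $\cot\pi\beta=b\cdot e$, these pairs are $b$-solutions.

\begin{rmk}\label{rmk:sharp}
Let $\F$ be constant and $s=e$. Let $u$ be the plane strain solution, homogeneous of degree $1+\beta_0$, with $p=\sin(\pi\beta_0)\tau_-^{\beta_0}$ and $\sigma'=\F pe$. By Proposition \ref{prop:identity} and homogeneity, its pair is $W_e$. Adding a large multiple of $(e,0)$ gives a solution of \eqref{eq:main} for both (P) and (C), with $F=0$, $\varphi=0$ and $S=B_1'$. It is no better than $C^{1,\beta_0}$.
\end{rmk}

The drift does not contribute to the energy. This gives the following estimate.

\begin{lem}\label{lem:cacc}
Let $b$ be constant. Let $w$ be a pair in $B_1$ with $\D g=\p_3P-b\cdot\nabla p$ and $\langle p,\eta^2g\rangle\le0$ for all $\eta\in C_c^\infty(B_1')$. Then for $r<1$,
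\[
\|g\|_{H^{1/2}(B_r')}+\|P\|_{L^2(B_r^+)}\le C_r\big(\|g\|_{H^{-1/2}(B_1')}+\|x_3P\|_{L^2(B_1^+)}\big).
\]
\end{lem}

\begin{proof}
Normalize the bracket to be one. Let $Q$ be a real Fourier multiplier whose symbol is smooth, equals $(|\xi|+ib\cdot\xi)|\xi|^{-2}$ for $|\xi|\ge1$, and has real part at least $c(1+|\xi|)^{-1}$. By \eqref{eq:nonlocal}, $\psi=g-Qq$ has a smooth Laplacian inside $\{\chi=1\}$. So $\psi$ is smooth there, with uniform local bounds. For $\eta$ supported in that set,
\[
0\ge\langle\eta q,\eta g\rangle=\langle\eta q,Q(\eta q)\rangle+\langle\eta q,[\eta,Q]q+\eta\psi\rangle .
\]
The commutator maps $H^{-3/2}$ to $H^{1/2}$. Hence $\|\eta q\|_{H^{-1/2}}\le C$. The bounds for $g=Qq+\psi$ and for $P=\E q+(P-\E q)$ follow.
\end{proof}

The lemma applies to the difference of two $b$-solutions. Applied to difference quotients, it shows that a $b$-solution has $g\in H^{3/2}_{loc}$, so that $g$ is continuous. Also, the norms on its right-hand side are compact with respect to $\|\cdot\|_2$. So if $w_k$ satisfy its hypotheses in $B_2$, with constant fields $b_k$, and $w_k\rightharpoonup w$ weakly with respect to $\|\cdot\|_2$, then
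\begin{equation}\label{eq:compact}
\limsup_k\|w_k\|_1\le C\|w\|_2 .
\end{equation}

Next we freeze $b$. The positivity of $p$ makes any regularity of $b$ unnecessary.

\begin{lem}\label{lem:freeze}
Let $w$ solve \eqref{eq:S} in $B_1$, and let $b_0$ be constant with $|b-b_0|\le\omega$. Then there is a $b_0$-solution $\tilde w$ in $B_{1/2}$ with
\[
\|w-\tilde w\|_{1/2}\le C\big(\omega\|P\|_{L^2(B_1^+)}+\sup|f|\big).
\]
\end{lem}

\begin{proof}
Take $\chi\in C_c^\infty(B_{3/4}')$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}'$. Put $q_0=\chi p$ and $\nu=\chi((b-b_0)p+f)$. The squared $\dot H^{-1/2}$ norm of a measure is its energy for the positive kernel $c|x-y|^{-1}$. Hence $\phi=\D^{-1}\di\nu$ satisfies
\[
\|\phi\|_{\dot H^{1/2}}\le C\|\nu\|_{\dot H^{-1/2}}\le C\big(\omega\|P\|_{L^2(B_1^+)}+\sup|f|\big).
\]
Let $\mathcal K$ be the cone of nonnegative elements of $\dot H^{-1/2}$ supported in $\overline{B_{3/4}'}$. We have $\langle q,L_{b_0}^{-1}q\rangle=\|q\|_{\dot H^{-1/2}}^2$. By the Lions--Stampacchia theorem \cite{LS} there is $\tilde q\in\mathcal K$ such that
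\[
\langle q-\tilde q,\tilde g\rangle\ge0\quad\text{for all }q\in\mathcal K,\qquad\text{where }\tilde g=g+\phi+L_{b_0}^{-1}(\tilde q-q_0).
\]
The choices $q=\tilde q+\eta$ and $q=(1\pm\eta)\tilde q$ give $\tilde g\ge0$ and $\tilde g\tilde q=0$. So $\tilde w=(\tilde g,P+\E(\tilde q-q_0))$ is a $b_0$-solution in $B_{1/2}$. Now choose $q=q_0$ and use $\langle q_0-\tilde q,g\rangle\le0$. This gives $\|\tilde q-q_0\|_{\dot H^{-1/2}}\le C\|\phi\|_{\dot H^{1/2}}$, which implies the estimate.
\end{proof}

\section{H\"older Estimates for the Reduced Problem}\label{sec:holder}

The next proposition is the source of all regularity for large friction.

\begin{prop}\label{prop:frozen}
There is $\alpha_0>0$ such that every $b$-solution in $B_1$ satisfies
\[
\|P\|_{C^{\alpha_0}(B_{1/4}^+)}\le C\|P\|_{L^2(B_1^+)} .
\]
\end{prop}

\begin{proof}
Normalize $\|P\|_{L^2(B_1^+)}=1$. Let $q=\chi p$ with $\chi\ge0$ and $\chi=1$ on $B_{7/8}'$. Then $q$ is a nonnegative measure of bounded mass, and $\D g+A_bq=h$ in $B_{3/4}'$ with $\|h\|_{C^1}\le C$.

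\emph{(i) The pressure is a subsolution.} In the open set $\Omega$ we have $q=0$, and therefore
\begin{equation}\label{eq:inOmega}
\D g=h+J*q\ge-C\quad\text{in }\Omega .
\end{equation}
Since $g$ is continuous and nonnegative, $\D g\ge-C$ in all of $B_{3/4}'$. Hence $A_bq\le C$ there, and \eqref{eq:mean} gives
\begin{equation}\label{eq:sub}
q\le\kappa_r*q+Cr\quad\text{in }B_{5/8}',\qquad r\le1/8 .
\end{equation}
In particular, $q$ is a bounded function in $B_{5/8}'$.

\emph{(ii) Comparison of gap and pressure.} Fix a point of $\Gamma\cap B_{1/2}'$, take it as the origin, and set
\[
T(r)=\int\frac{r\,dq(y)}{(r+|y|)^3}.
\]
We claim that, for $r\le r_0=1/100$,
\begin{equation}\label{eq:abc}
\sup_{B_{8r}'}q\le C(T(r)+r),\qquad\sup_{B_{2r}'}g\le Cr(T(r)+r),\qquad\sup_{B_r'}g\ge crT(r)-Cr^2 .
\end{equation}
The first bound follows from \eqref{eq:sub}.

For the second, let $N$ be the solution of $\D N=|B_4'|^{-1}\mathbf 1_{B_4'}-\delta_0$ supported in $\overline{B_4'}$, and put $N^r=N(\cdot/r)$. Then $|A_b^*N^r|\le C\min(|y|^{-1},r^2|y|^{-3})$. Using $g(0)=0$ and the first bound, we get
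\[
\fint_{B_{4r}'}g=\int N^rh-\int A_b^*N^r\,dq\le Cr(T(r)+r).
\]
As $\D g\ge-C$, this bounds the supremum over $B_{2r}'$.

For the third, \eqref{eq:inOmega} gives $\D g\ge k:=cT(r)/r-C$ in $\Omega\cap B_r'$. Suppose $k>0$. Apply the maximum principle to $g-k|x-x_1|^2/4$ in $\Omega\cap B_r'$, and let $x_1\in\Omega$ tend to $0$. This yields $\sup_{B_r'}g\ge kr^2/4$.

Finally, $\sup_{B_r'}g\le Cr^{-2}|\Omega\cap B_{2r}'|\sup_{B_{2r}'}g+Cr^2$. With \eqref{eq:abc} we obtain constants $C_1,c_1>0$ such that
\begin{equation}\label{eq:density}
T(r)\le C_1r\qquad\text{or}\qquad|\Omega\cap B_{2r}'|\ge c_1r^2 .
\end{equation}

\emph{(iii) Decay.} Let $\alpha_0\le1/2$ and
\[
\Theta(r)=\sup_{r\le\rho\le1/8}\rho^{-\alpha_0}\sup_{B_\rho'}q<\infty .
\]
In the first case of \eqref{eq:density} we have $\sup_{B_r'}q\le Cr$. In the second case we use \eqref{eq:sub}, the vanishing of $q$ on $\Omega$, and the bound $\kappa\ge c$ on $B_3'$. For $x\in B_r'$ they give
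\[
q(x)\le\Theta(r)r^{\alpha_0}\Big(\int\kappa\big(\tfrac xr-y\big)\max(1,|y|)^{\alpha_0}dy-cc_1\Big)+Cr .
\]
The integral is at most $1+C\alpha_0$. For small $\alpha_0$ we conclude in both cases that
\[
r^{-\alpha_0}\sup_{B_r'}q\le(1-c')\Theta(r)+C\qquad\text{for all }r\le r_0 .
\]
Since $\Theta$ is nonincreasing, this implies $\Theta(r)\le(1-c')\Theta(r)+C$. Thus $\sup_{B_r'}q\le Cr^{\alpha_0}$.

\emph{(iv) Conclusion.} Let $x\in B_{3/8}'\setminus\overline\Omega$ and $d=\min(r_0,\dist(x,\Gamma))$. Then $A_bq=h$ in $B_d'(x)$. Differentiating \eqref{eq:mean} with $r=d/2$ and using (iii), we obtain $|\nabla q(x)|\le Cd^{\alpha_0-1}$. Together with (iii) and $q=0$ in $\Omega$, this bounds $q$ in $C^{\alpha_0}(B_{3/8}')$. The estimate for the harmonic function $P$ follows.
\end{proof}

\begin{prop}\label{prop:var}
Let $w$ solve \eqref{eq:S} in $B_1$.
\begin{itemize}
\item[(i)] For each $\eps\in(0,1)$ there is $\omega_0>0$ with the following property. If $\operatorname{osc}b\le\omega_0$, then for $x\in B_{3/4}'$ and $r\le1/4$,
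\[
\Big(\fint_{B_r^+(x)}P^2\Big)^{1/2}\le C_\eps r^{-\eps}\big(\|P\|_{L^2(B_1^+)}+\operatorname{osc}f\big).
\]
\item[(ii)] There is $\alpha>0$ such that, if $[b]_\theta\le1$, then
\[
\|P\|_{C^\alpha(B_{3/4}^+)}+\|g\|_{C^{1,\alpha}(B_{3/4}')}\le C(\|w\|_1+[f]_\theta).
\]
\end{itemize}
\end{prop}

\begin{proof}
Let $\phi(r)$ be the left-hand side in (i). Let $\omega(r)$ and $\omega_f(r)$ be the oscillations of $b$ and $f$ on $B_r'(x)$. A constant may be subtracted from $f$. So Lemma \ref{lem:freeze} and Proposition \ref{prop:frozen} give, for $\rho\le r/8$,
\begin{align*}
\phi(\rho)&\le C\phi(r)+C(r/\rho)^{3/2}\big(\omega(r)\phi(r)+\omega_f(r)\big),\\
\inf_c\Big(\fint_{B_\rho^+(x)}|P-c|^2\Big)^{1/2}&\le C(\rho/r)^{\alpha_0}\phi(r)+C(r/\rho)^{3/2}\big(\omega(r)\phi(r)+\omega_f(r)\big).
\end{align*}
Iterating the first inequality with a fixed small ratio $\rho/r$ proves (i).

For (ii), normalize the right-hand side to one. Part (i) applies on small balls, so $\phi(r)\le C_\eps r^{-\eps}$. With $\rho=r^{1+\theta/3}$, the second inequality gives the bound $C_\eps r^{-\eps}(r^{\alpha_0\theta/3}+r^{\theta/2})$. For small $\eps$ this is a positive power of $\rho$. Campanato's criterion and interior estimates for harmonic functions bound $P$ in $C^\alpha$. The bound for $g$ then follows from \eqref{eq:nonlocal}.
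\end{proof}

Inside the contact set the problem is linear.

\begin{lem}\label{lem:contact}
Let $w$ solve \eqref{eq:S} in $B_1$ with $g=0$ and $[b]_\theta\le1$. Then
\[
\|p\|_{C^\theta(B_{1/2}')}\le C(\sup|P|+[f]_\theta).
\]
If moreover $\|\nabla b\|_{C^\alpha}\le1$, then $\sup_{B_{1/4}'}|\nabla p|\le C(\sup|P|+\|\nabla f\|_{C^\alpha})$.
\end{lem}

\begin{proof}
Normalize the respective bracket to one and fix $y$. With a cut-off $\eta$ put $\nu=\eta\,((b-b(y))p+f-f(y))$. By \eqref{eq:nonlocal}, the function $v=q+A_{b(y)}^{-1}\di\nu\in L^2$ solves $A_{b(y)}v=h$ near $y$. By \eqref{eq:mean} it is smooth there, with uniform bounds.

The operator $A_{b(y)}^{-1}\di$ is a singular integral with a smooth homogeneous symbol, and $|\nu(x)|\le C|x-y|^\theta$. Split $\nu$ at distance $2r$ from $y$. This shows that $q$ is within $Cr^\theta$ of a constant in the $L^2$ mean over $B_r'(y)$, which proves the first estimate.

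Under the further assumption, $\nu$ is the sum of a $C^{1,\alpha}$ function and of $\eta(b-b(y))(p-p(y))=O(|x-y|^{1+\theta})$. The same splitting approximates $q$, up to $Cr^{1+\min(\alpha,\theta)}$, by an affine function with bounded coefficients.
\end{proof}

\section{Flat Solutions and Global Solutions}\label{sec:flat}

\subsection{Flat solutions}
Fix $b$ and $e$, and write $\tau=x\cdot e$ and $\zeta=x\cdot e^\perp$. The linearization of \eqref{eq:S} at $W_e$ is
\begin{equation}\label{eq:lin}
\D g=\p_3P-b\cdot\nabla p,\qquad g=0\text{ on }\{\tau<0\},\qquad p=0\text{ on }\{\tau>0\}.
\end{equation}
Pairs solving \eqref{eq:lin} satisfy $\langle p,\eta^2g\rangle=0$, as one sees by translating $g$ slightly in the direction $e$. So Lemma \ref{lem:cacc} applies to them.

The family $aW_{e,t}$ depends in a $C^1$ way on $(a,e,t)$ with respect to $\|\cdot\|_1$, and the derivative is continuous in $b$. Its tangent space at $W_e$ is
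\[
\T=\operatorname{span}\{W_e,\ \p_\tau W_e,\ \dot W_e\},\qquad\dot W_e=\zeta\,\p_\tau W_e+\dot\beta\,\p_\beta W_e ,
\]
where the dot is the derivative with respect to the angle of $e$. The space $\T$ consists of solutions of \eqref{eq:lin} and is invariant under rescaling. Its elements satisfy $\|Y\|_R\le CR^{\theta-\delta}\|Y\|_1$ for $R\ge1$.

\begin{lem}\label{lem:lin}
\begin{itemize}
\item[(i)] Let $w$ be a global solution of \eqref{eq:lin} with $\|w\|_R\le CR^{\beta'}$ for $R\ge1$ and some $\beta'<1$. Then $w\in\T$.
\item[(ii)] Every solution of \eqref{eq:lin} in $B_1$ satisfies $\inf_{Y\in\T}\|w-Y\|_r\le Cr^\theta\|w\|_1$ for $r\le1$.
\end{itemize}
\end{lem}

\begin{proof}
(i) We may assume $\beta'>\beta=\beta(b,e)$. Suppose first that $w$ does not depend on $\zeta$. Then $H=\p_3P+i\p_\tau P$ is holomorphic in $z$. The boundary conditions say that $\Imm(z^{-\beta}H)=0$ on $\R\setminus\{0\}$. By reflection and the polynomial bounds at zero and infinity, $z^{-\beta}H$ is a real Laurent polynomial. Hence $P=\sum_jc_j\Imm z^{\beta+j}$. Local square integrability and the growth bound leave only $j=-1,0$. As $P$ determines $g$, we get $w\in\operatorname{span}\{\p_\tau W_e,W_e\}$.

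In general, Lemma \ref{lem:cacc} applied to difference quotients gives $\|\p_\zeta^jw\|_R\le CR^{\beta'-j}$. Since $R^2\|\cdot\|_R$ is nondecreasing in $R$, it follows that $\p_\zeta^3w=0$. Now $\p_\tau W_e$ and $W_e$ grow exactly like $R^{\beta-1}$ and $R^\beta$. So the first step gives $\p_\zeta^2w=0$, and then $\p_\zeta w=c\,\p_\tau W_e$. It applies once more to $w-c\dot W_e$.

(ii) Otherwise there are $b_k,e_k$ and solutions $w_k$ with $\|w_k\|_1\le1$ for which the following holds. Put $D_k(r)=\inf_{Y\in\T_k}\|w_k-Y\|_r$. For some dyadic $r_k\to0$, the number $r_k^{-\theta}D_k(r_k)$ tends to infinity and is the maximum of $r^{-\theta}D_k(r)$ over dyadic $r\in[r_k,1]$.

Let $Y_k$ attain $D_k(r_k)$, and put $v_k=(w_k-Y_k)_{0,r_k}/D_k(r_k)$. Summing the differences of the minimizers at consecutive dyadic scales gives $\|v_k\|_R\le CR^\theta$ for $1\le R\le1/r_k$. By Lemma \ref{lem:cacc} and (i), a subsequence converges weakly to some $v\in\T$. Choose $Y_k'\in\T_k$ with $Y_k'\to v$. Then \eqref{eq:compact} gives $\|v_k-Y_k'\|_1\to0$. But $v_k$ has distance one from $\T_k$.
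\end{proof}

\begin{lem}\label{lem:improve}
There is $C_0$ such that for every $\rho\in(0,1/8)$ there are $\eps_0,C_\rho>0$ with the following property. Let $w$ be a $b$-solution in $B_{1/2}$ with $\|w-W_{e,t}\|_{1/2}\le\eps\le\eps_0$ and $|t|\le\eps_0$. Then, for some $a',e',t'$,
\[
\|w-a'W_{e',t'}\|_\rho\le C_0\rho^\theta\eps,\qquad|a'-1|+|e'-e|+|t'-t|\le C_\rho\eps .
\]
\end{lem}

\begin{proof}
Suppose this fails along a sequence with $\eps_k,t_k\to0$ and $(b_k,e_k)\to(b,e)$. By Lemma \ref{lem:cacc}, a subsequence of $v_k=(w_k-W_{e_k,t_k})/\eps_k$ converges weakly to a pair $v$ with $\|v\|_{1/2}\le1$. By Proposition \ref{prop:var}, $w_k\to W_e$ locally uniformly. On compact subsets of $\{\tau<0\}$ we thus eventually have $p_k>0$, and so $g_k=0$. Likewise $p_k=0$ on compact subsets of $\{\tau>0\}$. Hence $v$ solves \eqref{eq:lin}.

Lemma \ref{lem:lin} gives $Y\in\T$, with coefficients bounded by $C_\rho$, such that $\|v-Y\|_{2\rho}\le C\rho^\theta$. Change the parameters $(1,e_k,t_k)$ by $\eps_k$ times these coefficients, so that $(w_k-a_k'W_{e_k',t_k'})/\eps_k\rightharpoonup v-Y$. The left-hand side is a difference of $b_k$-solutions. So \eqref{eq:compact} bounds the upper limit of its norm $\|\cdot\|_\rho$ by $C\rho^\theta$. For large $C_0$ this is a contradiction.
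\end{proof}

\begin{prop}\label{prop:flat}
There are $\eps_1,\alpha_1>0$ with the following property. Let $w$ solve \eqref{eq:S} in $B_1$, and suppose that
\[
\|w-W_e\|_1+[b]_\theta+[f]_\theta\le\eps_1,
\]
where $W_e$ is formed with $b(0)$. Then $\Gamma\cap B_{1/2}'$ is a $C^{1,\alpha_1}$ graph. For each $x_0$ in it there are $a\in[\frac12,2]$ and $e_0$ such that, with $\beta=\beta(b(x_0),e_0)$,
\begin{equation}\label{eq:exp}
|r^{-\beta}w_{x_0,r}-aW_{e_0}|\le Cr^{\alpha_1}\quad\text{pointwise on the unit half-ball},\qquad r\le1/8 .
\end{equation}
Here $W_{e_0}$ is formed with $b(x_0)$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:var} and interpolation, closeness in $\|\cdot\|_1$ implies uniform closeness on smaller balls, with a power loss. Since $g=p=0$ on $\Gamma$, the set $\Gamma\cap B_{1/2}'$ lies within $C\eps_1^c$ of $\{\tau=0\}$. After rescaling around $x_0$ by the factor $1/4$, we may therefore assume that $x_0=0\in\Gamma$ and $\|w-W_e\|_1\le\eps$. Here $\eps$ is a small number, fixed before $\eps_1$. All half-plane solutions are now formed with $b(0)$.

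For a small $\rho$ put $\eps_k=\eps\rho^{k\delta}$. We construct $m_k,e_k,t_k$, starting from $1,e,0$, such that $w_k=w_{0,\rho^k}/m_k$ satisfies
\begin{equation}\label{eq:ind}
\|w_k-W_{e_k,t_k}\|_1\le\eps_k,\qquad|t_k|\le C\eps_k^c,\qquad m_k\ge\tfrac12\rho^{k(\theta-3\delta)} .
\end{equation}
Assume this for $k$. The data $b$ and $f$ of $w_k$ have $C^\theta$ seminorms at most $C\eps_1\rho^{3k\delta}$. By Lemmas \ref{lem:freeze} and \ref{lem:improve},
\[
\|w_k-a_k'W_{e_{k+1},t_k'}\|_\rho\le C\rho^\theta\eps_k+C_\rho\eps_1\rho^{3k\delta},\qquad|a_k'-1|+|e_{k+1}-e_k|+|t_k'-t_k|\le C_\rho\eps_k .
\]
Set $m_{k+1}=m_ka_k'\rho^{\beta(b(0),e_{k+1})}$ and $t_{k+1}=t_k'/\rho$. Then
\[
\|w_{k+1}-W_{e_{k+1},t_{k+1}}\|_1\le C\rho^{3\delta}\eps_k+C_\rho\eps_1\rho^{3k\delta}\le\eps_{k+1},
\]
if we choose first $\rho$, then $\eps$, and then $\eps_1$ small. For small $\eps$ we also have $\prod_j a_j'\ge\frac12$, which gives the bound for $m_{k+1}$, and $|t_{k+1}|\le1/4$. The gap and the pressure of $w_{k+1}$ vanish at the origin. So uniform closeness improves the last bound to $|t_{k+1}|\le C\eps_{k+1}^c$. This proves \eqref{eq:ind}.

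The vectors $e_k$ converge geometrically to some $e_0$. With $\beta=\beta(b(0),e_0)$, the numbers
\[
m_k\rho^{-k\beta}=\prod_{j<k}a_j'\,\rho^{\beta(b(0),e_{j+1})-\beta}
\]
converge geometrically to some $a$ close to one. Together with \eqref{eq:ind} and interpolation, this gives \eqref{eq:exp}.

By \eqref{eq:exp}, in $B_r'(x_0)$ we have $g>0$ where $(x-x_0)\cdot e_0>Cr^{1+\alpha_1/2}$, and $p>0$ where $(x-x_0)\cdot e_0<-Cr^{1+\alpha_1/2}$. This holds at every $x_0\in\Gamma\cap B_{1/2}'$, with $e_0$ close to $e$. So $\Gamma\cap B_{1/2}'$ is a $C^{1,\alpha_1/2}$ graph, and it remains to rename $\alpha_1$.
\end{proof}

\subsection{Global solutions}
We call $w$ an \emph{admissible global solution} if it is a nonzero $b$-solution in the whole space, $g(0)=p(0)=0$, and $\|w\|_R\le CR^{\beta'}$ for $R\ge1$ and some $\beta'\in(0,1)$. By Proposition \ref{prop:var}, $|P|$, $|\nabla g|$ and their H\"older seminorms on unit balls are then $O((1+|x|)^{\beta'})$. Hence $P=\E p$. As in \eqref{eq:inOmega}, we obtain
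\begin{equation}\label{eq:global}
\D g=-A_bp\ge0 .
\end{equation}
Neither $g$ nor $p$ vanishes identically. Indeed, if $p\equiv0$, then $g$ is harmonic with an interior minimum zero, so $w=0$. If $g\equiv0$, then $0=p(0)=\kappa*p(0)$, so again $w=0$.

\begin{lem}\label{lem:half}
An admissible global solution equals $aW_e$ for some $a>0$ and some $e$ in each of the following cases:
\begin{itemize}
\item[(i)] $g=0$ on a half-plane and $p=0$ on its complement;
\item[(ii)] for every $y\in\R^2$, the function $\delta_yp$ does not change sign.
\end{itemize}
\end{lem}

\begin{proof}
In case (i), a translate of $w$ lies in $\T$ by Lemma \ref{lem:lin}. Since $p$ is locally bounded, $w=aW_{e,t}$ with $a>0$. Then $g(0)=p(0)=0$ gives $t=0$.

In case (ii), the closed sets $\{y:\pm\delta_yp\ge0\}$ are opposite to each other and cover the plane. So they intersect on every circle about the origin. Thus $p$ has arbitrarily small periods and depends on one variable only. By (ii) it is monotone. As $p(0)=0$ and $p\not\equiv0$, the set $\{p>0\}$ is a half-plane, and (i) applies.
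\end{proof}

The next result is the only place where the size of $b$ is restricted.

\begin{prop}\label{prop:class}
If $|b|\le1/\sqrt3$, every admissible global solution equals $aW_e$ for some $a>0$ and some $e$.
\end{prop}

\begin{proof}
\emph{(i) Increments.} We claim that
\begin{equation}\label{eq:incr}
L_b\,\delta_yg=\delta_yp .
\end{equation}
Both sides are continuous and grow sublinearly. By \eqref{eq:global}, their difference annihilates all Schwartz functions whose Fourier transform is supported away from the origin. So it is a constant. Testing with $R^{-2}\phi(\cdot/R)$ shows that this constant is $O(R^{\beta'-1})$, hence zero.

\emph{(ii) Convexity.} Let $v=\delta_yg+\delta_{-y}g$. Where $v<0$ we have $g>0$ and $p=0$, so $L_bv\ge0$ there by \eqref{eq:incr}. Let $\Psi$ be smooth and convex, with $\Psi=0$ on $[0,\infty)$ and $0<\Psi(t)\le|t|$ for $t<0$. By \eqref{eq:levy}, $L_b\Psi(v)\le\Psi'(v)L_bv\le0$. Hence \eqref{eq:mean} gives $\Psi(v)\le\kappa_R*\Psi(v)$ for all $R$.

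By \eqref{eq:global}, the measure $\D g$ has mass at most $CR^{1+\beta'}$ in $B_{2R}'$. Write $g$ there as the potential of this measure for the kernel $\frac1{2\pi}\log(|x|/R)$, plus a harmonic function. The latter has second derivatives $O(R^{\beta'-1})$ in $B_{3R/2}'$. A second difference of the logarithm has $L^1$ norm at most $C_y\log R$ on $B_{3R}'$. Therefore
\[
\int_{B_R'}|v|\le C_yR^{1+\beta'}\log R\qquad\text{for large }R .
\]
Summing over dyadic annuli, we find $\kappa_R*\Psi(v)\to0$ pointwise as $R\to\infty$. Thus $v\ge0$, and $g$ is convex.

\emph{(iii) The contact set.} Let $\Sigma$ be the recession cone of the convex set $\Lambda=\{g=0\}$. Fix $\beta''\in(\beta',1)$, and let $R_j$ maximize $R^{-\beta''}\|w\|_R$ on $[j,\infty)$. By Proposition \ref{prop:var}, a subsequence of $w_{0,R_j}/\|w\|_{R_j}$ converges locally uniformly to an admissible global solution $w_\infty$.

The sets $\Lambda/R$ decrease to $\Sigma$ as $R\to\infty$. So $g_\infty$ is convex and vanishes on $\Sigma$, while $p_\infty$ vanishes off $\Sigma$. As neither function is zero, $\Sigma$ is a sector of opening in $(0,\pi]$.

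Let $y\in\p\Sigma\setminus\{0\}$. By convexity $\delta_yg_\infty\le0$, with equality at the origin. Also $\delta_yp_\infty(0)=0$. Now \eqref{eq:incr} and \eqref{eq:levy} give
\[
0=\int J_b(z)\,\delta_yg_\infty(-z)\,dz ,
\]
so $\delta_yg_\infty\equiv0$. If the opening were less than $\pi$, the convex function $g_\infty$ would have two independent periods and would vanish. Hence $\Sigma$ is a half-plane, and so is $\Lambda$. Lemma \ref{lem:half}(i) completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:holder}--\ref{thm:fb}}\label{sec:proofs}

All statements are local. We work with the solution $w$ of \eqref{eq:S} given by \eqref{eq:gf}, and rescale a neighbourhood of a slip point to $B_1$. Near the boundary, $u-u_F$ differs by a smooth function from the Boussinesq--Cerruti potential of a cut-off of the traction $(-\F ps,p)$. The kernel of this potential is homogeneous of degree $-1$ and smooth away from the origin in the closed half-space.

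\begin{proof}[Proof of Theorem \ref{thm:holder}]
Consider first (C). Near a slip point, $b$ has arbitrarily small oscillation after a modification on a $p$-null set. Proposition \ref{prop:var}(i) with $\eps=\delta$ and the trace estimate give $p(B_r'(x))\le Cr^{1+\theta}$. Hence the potential, and with it $u$, is of class $C^\theta$ near the point. So $S$ is open and $b\in C^\theta_{loc}(S)$. For (P) this holds by assumption.

In both cases Proposition \ref{prop:var}(ii) now gives $p\in C^\alpha_{loc}(S)$. The traction is therefore H\"older continuous, and the Schauder estimates for the traction problem give $u\in C^{1,\alpha}_{loc}(B_1^+\cup S)$.
\end{proof}

In particular $b$ is locally Lipschitz on $S$ in case (C) as well.

\begin{proof}[Proof of Theorem \ref{thm:fb}(i)]
Let $x_0$ be regular. The harmonic function $P(x_0+\cdot)-a\Imm z^\beta$ has boundary values $o(|x|^\beta)$. Since $\beta<1$, it is $o(|x|^\beta)$ in the half-ball too. Thus $a^{-1}r^{-\beta}w_{x_0,r}\to W_e$ uniformly. The $C^\theta$ seminorms of the rescaled $b$ and $f$ are $O(r^{\theta-\beta})$. So Proposition \ref{prop:flat} applies for small $r$, and \eqref{eq:exp} shows that all nearby free boundary points are regular.
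\end{proof}

The remaining proofs use a common blow-up procedure. Fix $\beta\in(0,1)$. For $x\in\Gamma\cap\overline{B_{1/2}'}$ and dyadic $r\le1/4$ put
\[
m(x,r)=r^{-\beta}\|w\|_{x,r}.
\]
Call $(x,r)$ a \emph{record} if $m(x,r)\ge m(x,r')$ for all dyadic $r'\in[r,1/4]$. If $\sup_rm(x,r)<\infty$, then $x$ has order at least $1+\beta$, by the rescaled Proposition \ref{prop:var}(ii). Otherwise $x$ has records with arbitrarily large $m$.

\begin{lem}\label{lem:blowup}
Let $(x_k,r_k)$ be records with $m(x_k,r_k)\to\infty$. Then a subsequence of $w_k=w_{x_k,r_k}/\|w\|_{x_k,r_k}$ converges locally uniformly to an admissible global solution for the field $b(\lim x_k)$. If the limit is $aW_e$, then for large $k$ the pair $w_k/a$ satisfies the hypotheses of Proposition \ref{prop:flat}, and $x_k$ is regular.
\end{lem}

\begin{proof}
Since $\|w\|_{x,r}\le C$, we have $r_k\to0$. The record property gives $\|w_k\|_R\le CR^\beta$ for $1\le R\le1/(4r_k)$. The fields $b$ and $f$ are H\"older continuous with an exponent larger than $\beta$ and $\theta$. So the $C^\theta$ seminorms of the data of $w_k$ tend to zero on compact sets. Proposition \ref{prop:var}(ii) gives the convergence, and the limit has norm $\|\cdot\|_1$ equal to one. The last assertion follows.
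\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
Fix $\beta\in[\beta_0,1)$. By Lemma \ref{lem:blowup} and Proposition \ref{prop:class}, there is $M\ge\sup_xm(x,1/4)$ with the following property. At every record with $m>M$, Proposition \ref{prop:flat} applies to a multiple of $w_{x,r}$.

Let $x\in\Gamma\cap\overline{B_{1/2}'}$. If $m(x,r)\le M$ for all $r$, then $x$ has order at least $1+\beta$. Otherwise let $r_*$ be the largest dyadic radius with $m(x,r_*)>M$. This is a record, and $m(x,r_*)\le CM$. So $x$ is regular, and \eqref{eq:exp} gives
\[
\|w\|_{x,r}\le CMr_*^\beta(r/r_*)^{\beta_0}\le CMr^{\beta_0}\qquad\text{for }r\le r_* .
\]
As $\beta<1$ is arbitrary, every non-regular point is degenerate.

In both cases $\|w\|_{x,r}\le Cr^{\beta_0}$ for all $r\le1/4$, uniformly in $x$. Proposition \ref{prop:var}(ii) turns this into $|P|\le Cr^{\beta_0}$ on $B_{r/2}^+(x)$. Now let $y\notin\overline\Omega$ have small distance $d$ from $\Gamma$. Lemma \ref{lem:contact}, rescaled to $B_d'(y)$, bounds the $C^{\beta_0}$ seminorm of $p$ on $B_{d/2}'(y)$ independently of $d$. Since $p=0$ on $\overline\Omega$, we conclude that $p\in C^{\beta_0}_{loc}$. The Schauder estimates give $u\in C^{1,\beta_0}_{loc}$.
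\end{proof}

For arbitrary friction we replace Proposition \ref{prop:class} by an estimate for the quantity
\[
I_y(B)=\int_B\int_B\frac{\mathbf 1_{\{\delta_yp<0\}}(x)\,(\delta_yp)_+(x')}{|x-x'|^3}\,dx\,dx' ,
\]
which measures how much the pressure crosses its translates.

\begin{prop}\label{prop:kato}
Under the assumptions of Theorem \ref{thm:fb}(ii) we have $p\in W^{1,1}_{loc}(B_1')$. Moreover, $I_y(B_{3/4}')\le C_\eps|y|^{1-\eps}$ for small $y$ and every $\eps>0$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:holder}, $b\in C^{1,\alpha}$. We absorb the smooth function $\di f$ into $h$, so that \eqref{eq:nonlocal} reads
\[
\D g+|D|q+\di(bq)=h ,
\]
with $q=\chi p\in C^\alpha$. All estimates below are local in the interior of $\{\chi=1\}$. As before, \eqref{eq:inOmega} holds and $\D g\ge-C$. Thus $\D g$ is a measure, and $J*q$ is integrable over $\Omega$.

The bound \eqref{eq:sub} persists at each point $x$, with the kernel $\kappa$ belonging to $b(x)$. Indeed, freezing $b$ at $x$ produces in \eqref{eq:mean} an additional term bounded by
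\[
C\int_{B_r'}|z|^{-2}\,|b(x-z)-b(x)|\,dz\le Cr .
\]
The proof of \eqref{eq:abc} is then unchanged. For $x\notin\Gamma$ let $d=\dist(x,\Gamma)$, and let $T$ be the quantity $T(d)$ formed at a nearest point $x_0\in\Gamma$. It suffices to consider small $d$.

\emph{(i) The measure $\D g$ is absolutely continuous.} Let $x\in\Omega$. On $B_{d/2}'(x)$ the function $J*q$ is comparable to $T/d$, and $g\le Cd(T+d)$. The interior gradient estimate gives $|\nabla g(x)|\le Cd\,(J*q(x)+1)$.

Let $\psi_\eps=\mathbf 1_\Omega\min((d/\eps-1)_+,1)$. Then
\[
\int|\nabla g||\nabla\psi_\eps|\le C\int_{\Omega\cap\{d<2\eps\}}(J*q+1)\to0 .
\]
Since $\nabla g=0$ off $\Omega$, testing \eqref{eq:inOmega} with $\eta\psi_\eps$ shows that $\D g=\mathbf 1_\Omega(h+J*q)\in L^1$.

\emph{(ii) The gradient of $q$ is integrable.} Let $x\notin\overline\Omega$. By \eqref{eq:abc} and the Poisson formula, $|P|\le C(T+d)$ on $B_d^+(x)$. So Lemma \ref{lem:contact} gives $|\nabla q(x)|\le C(T/d+1)$.

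Suppose that $T\ge C_2d$ for a large constant $C_2$. By \eqref{eq:abc} there is $x^*\in\overline{B_d'(x_0)}$ with $g(x^*)\ge cdT$. Let $d^*=\dist(x^*,\Gamma)\le d$. By the first bound in \eqref{eq:abc}, the quantity $T(d^*)$ formed at the point of $\Gamma$ nearest to $x^*$ is at most $CT$. The second bound then gives $g(x^*)\le Cd^*T$. Hence $d^*\ge cd$. On the disc $B_{d^*/2}'(x^*)\subset\Omega$ we have $J*q\ge cT/d$.

Attach such a disc to each Whitney square of the complement of $\overline\Omega$ that contains a point with $T\ge C_2d$. The radius of the disc and its distance from $\Gamma$ are comparable to the size of the square, and it lies within a comparable distance of the square. So the discs have bounded overlap, and
\[
\int_{\{q>0\}}|\nabla q|\le C+C\int_\Omega J*q<\infty .
\]
Approximating the continuous function $q$ by $(q-\eps)_+$, we obtain $p\in W^{1,1}_{loc}$. By the equation and (i), $|D|q$ is locally integrable as well.

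\emph{(iii) Kato's inequality.} Let $v=\delta_yg$ and $k=-\delta_yq$. Then
\[
\D v=|D|k+b\cdot\nabla k+\mathcal R,\qquad\mathcal R=\delta_yh-\delta_yb\cdot\nabla q(\cdot+y)-\delta_y(q\di b).
\]
We claim that $\|\mathcal R\|_{L^1}\le C_\eps|y|^{1-\eps}$. Only $\delta_y\di b$ in case (C) needs an argument. There $\nabla u'$ is, up to a smooth function, a singular integral of a cut-off of the traction, which lies in $W^{1,1}\cap L^\infty$. The increments of this traction are $O(|y|^{1/l})$ in $L^l$ for every $l>1$. So the same holds locally for $\nabla u'$ and for $\nabla b$.

Complementarity gives $vk\ge0$. Hence the indicator $Z$ of $\{v>0\}\cup\{k>0\}$ satisfies $Zv=v_+$ and $Zk=k_+$. With the kernel $\kappa$ of $|D|$ we have, pointwise,
\[
\fint_{B_r'(\cdot)}v_+-v_+\ge Z\Big(\fint_{B_r'(\cdot)}v-v\Big),\qquad\kappa_r*k_+-k_+\ge Z(\kappa_r*k-k)+Z\,\kappa_r*k_- .
\]
Divide these inequalities by $r^2$ and $r$, respectively, and let $r\to0$. By (i), (ii) and \eqref{eq:mean}, the difference quotients of $v$ and $k$ converge in $L^1_{loc}$. Also $r^{-1}\kappa_r\to(\int\Phi)J$ away from the origin. By Fatou's lemma,
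\[
\D v_+\ge Z\D v,\qquad-|D|k_+\ge-Z|D|k+Z\,J*k_- .
\]
Moreover $Zb\cdot\nabla k=b\cdot\nabla k_+$ almost everywhere. Adding, we arrive at
\[
\D v_+-|D|k_+-b\cdot\nabla k_+\ge Z\,J*k_--|\mathcal R| .
\]
Test this with a cut-off equal to one on $B_{3/4}'$. Since $\|v\|_{L^1}+\|k\|_{L^1}\le C|y|$, the bound for $I_y$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fb}(ii)]
Let $y_1,y_2,\dots$ be dense in $\R^2$. We claim that there are $N$ and $M$ such that every record $(x,r)$ with $x$ non-regular and $m(x,r)\ge M$ satisfies
\begin{equation}\label{eq:lower}
\sum_{j\le N}I_{ry_j}(B_{Nr}'(x))\ge N^{-1}r\,\|w\|_{x,r}\ge N^{-1}Mr^{1+\beta}.
\end{equation}
Otherwise there is a sequence of such records which violates the first inequality, with $N\to\infty$, $m\to\infty$ and $Nr\to0$. Let $w_\infty$ be a limit given by Lemma \ref{lem:blowup}. After division by $r\|w\|_{x,r}$, the sum in \eqref{eq:lower} is the corresponding sum for the normalized rescaling. By local uniform convergence, no $\delta_{y_j}p_\infty$ changes sign. By density the same holds for all $y$. Then Lemma \ref{lem:half}(ii) and Lemma \ref{lem:blowup} show that the points are eventually regular, a contradiction.

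For dyadic $r$ let $E(r)$ be the set of non-regular $x$ for which $(x,r)$ is a record with $m(x,r)\ge M$. The quantity $I_y$ is superadditive over disjoint discs. By \eqref{eq:lower} and Proposition \ref{prop:kato}, a $2Nr$-separated subset of $E(r)$ thus has at most $C_\eps r^{-\beta-\eps}$ points for small $r$. So $E(r)$ is covered by that many discs of radius $2Nr$.

A non-regular point which does not have order at least $1+\beta$ belongs to $E(r)$ for infinitely many dyadic $r$. Since $\sum_r r^{\beta+2\eps}r^{-\beta-\eps}<\infty$, the set of these points has zero $\mathcal H^{\beta+2\eps}$ measure for every $\eps>0$. Covering $S$ by countably many neighbourhoods completes the proof.
\end{proof}

\end{document}
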